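\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exm}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\kk}{\varkappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\im}{\operatorname{im}}

\begin{document}

\title[Fibration theorems for Alexandrov spaces]{Almost nonnegative curvature and new fibration theorems for Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an almost nonnegatively curved Alexandrov space is a locally trivial fiber bundle over the nilmanifold of any torsion-free nilpotent quotient of its fundamental group. No restriction is placed on the singularities. We also confirm Yamaguchi's conjecture that an Alexandrov space collapsing to a space with weak singularities is a locally trivial bundle over it.
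\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A theorem of Yamaguchi \cite{Yam91} says that a closed manifold of almost nonnegative sectional curvature fibers, up to a finite cover, over a torus of dimension $b_1$. Kapovitch, Petrunin and Tuschmann \cite{KPT} showed that a finite cover even fibers over a nilmanifold with simply connected fiber. For Alexandrov spaces such statements have been known only under restrictions on the singularities. Here we remove the restrictions.

\begin{thm}\label{nil}
For each $n$ there is $\eps(n)>0$ with the following property. Let $X$ be a compact $n$-dimensional Alexandrov space with curvature $\geq-1$ and $\diam X\leq\eps(n)$. Let $\pi_1(X)\to\Lambda$ be an epimorphism onto a torsion-free nilpotent group, and let $N$ be the Malcev completion of $\Lambda$. Then there is a locally trivial fibration $X\to\Lambda\backslash N$ which induces this epimorphism.
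\end{thm}

Recall that $N$ is the simply connected nilpotent Lie group containing $\Lambda$ as a lattice. Our Alexandrov spaces are complete, connected and finite dimensional, and they may have boundary.

\begin{cor}\label{cor}
After decreasing $\eps(n)$, every $X$ as in Theorem \ref{nil} has the following properties.
\begin{enumerate}[(i)]
\item $X$ is a fiber bundle over the torus of dimension $b_1(X)$.
\item A cover of $X$ of degree at most $C(n)$ is a fiber bundle over a nilmanifold, and the fiber is connected with finite fundamental group.
\item A finite cover of $X$ is a fiber bundle over a nilmanifold with simply connected fiber.
\end{enumerate}
\end{cor}

Chen, Ge and Han \cite{CGH} proved that an almost nonnegatively curved Alexandrov space with infinite fundamental group has Euler number zero, and pointed out that no fibration theorem was available there. Corollary \ref{cor} supplies one.

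\begin{exm}
Let $P$ be a three-dimensional Heisenberg nilmanifold with its central circle action. Let $S_m$ be the spherical suspension of the lens space $S^3/\Z_m$ with the Hopf action. Shrinking $P$ and $S_m$ gives metrics on $(P\times S_m)/S^1$ with curvature $\geq-1$ and arbitrarily small diameter. At the singular points the volume of the space of directions is of order $1/m$. Thus the class in Theorem \ref{nil} contains spaces with arbitrarily sharp singularities.
\end{exm}

The main difficulty is already present when the base does not collapse. Suppose that $X$ is Gromov--Hausdorff close to a space $Y$ with only weak singularities. Yamaguchi \cite{Yam96} constructed an almost Lipschitz submersion $X\to Y$ and conjectured that it is a locally trivial fibration. The following partial results are known.
\begin{itemize}
\item The map is locally trivial if all its fibers are topological manifolds without boundary of the expected dimension (Rong and Xu \cite{RX}).
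\item The map is always a Hurewicz fibration (Xu and Yao \cite{XY}).
\item A locally trivial fibration exists if the spaces of directions of $X$ have volume large enough in comparison with the singularities of $Y$ (Fujioka \cite{Fuj}).
\item Wang \cite[Theorem A]{Wan}, building on \cite{HHWZ}, proved the conclusion of Corollary \ref{cor}(ii) when every point of $X$ is almost regular. His curvature assumption is weaker than ours: a lower Alexandrov bound and almost nonnegative Ricci curvature in the RCD sense.
\end{itemize}

Our second theorem needs no assumption on the singularities of $X$.

\begin{thm}\label{yam}
For each $k\geq1$ there is $\delta(k)>0$ with the following property. Let $\delta\leq\delta(k)$ and $\ell\leq1$. Let $X$ and $Y$ be Alexandrov spaces with curvature $\geq-1$, where $\dim Y=k$ and every point of $Y$ has a $(k,\delta)$-strainer of length $\ell$. If
\[
d_{GH}(X,Y)<\eps\leq\delta^4\ell/4,
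\]
then there is a locally trivial fibration $f:X\to Y$ which is a $C(k)\eps$-Gromov--Hausdorff approximation and a $\kk$-almost Lipschitz submersion. Here $\kk=\kk(k,\delta)\to0$ as $\delta\to0$.
\end{thm}

The terminology is recalled in Appendix \ref{app}. Theorem \ref{yam} confirms the conjecture in the sense that the almost Lipschitz submersion can be chosen locally trivial. We construct the map anew and make no claim about arbitrary almost Lipschitz submersions. Some assumption on $Y$ is necessary: thin convex surfaces collapse to a segment, and $S^2$ does not fiber over a segment.

The proofs have two ingredients. The first is a covering argument in which, as in \cite{CGH}, an estimate depending only on the dimension is applied to finite covers that residual finiteness makes arbitrarily deep. Such arguments go back to Gromov and to \cite{Yam91}. In \cite{CGH} the estimate bounds an index or a Betti number. Here it bounds the failure of a map to $\Lambda\backslash N$ to be a submetry. The nilmanifold $\Lambda\backslash N$ is collapsed, but a deep cover of it is not. We fiber over that cover equivariantly and then descend.

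The second ingredient is new, and gives Theorem \ref{yam}. Perelman's fibration theorem applies to positive combinations of distance functions, whereas gluing local charts produces combinations with both signs. We remove the signs by multiplying $X$ by a Euclidean space, which preserves the curvature bound. For instance, the level sets of $|a\,\cdot|-|b\,\cdot|$ on $X$ are homeomorphic to those of
\[
(x,t)\mapsto(|ax|+st,\ |bx|+st)
\]
on $X\times\R$. For small $s>0$ this map is regular in Perelman's sense wherever $a$ and $b$ are seen at an obtuse angle. Lemma \ref{key} is the general form of this observation.

\section{Proof of Theorem \ref{yam}}\label{sec2}

We prove a more general statement, which is needed in Section \ref{sec3}. Call a map $h:X\to Y$, not necessarily continuous, an \emph{$(\eps,\ell)$-submetry} if preimages of bounded sets are bounded and the following hold for all $x\in X$:
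\begin{enumerate}
\item[(S1)] $|h(x)h(x')|\leq|xx'|+\eps$ whenever $|xx'|\leq\ell$;
\item[(S2)] if $|h(x)y|\leq\ell$, there is $x'$ with $|xx'|\leq|h(x)y|+\eps$ and $|h(x')y|\leq\eps$.
\end{enumerate}
In this section $C$ denotes constants depending only on $k$, and $\kk$ denotes functions of $(k,\delta)$ which tend to $0$ with $\delta$. Both may change from line to line. The symbol $O(\kk)$ stands for a quantity of norm at most $\kk$.

\begin{thm}\label{gen}
Let $Y,\delta,\ell$ be as in Theorem \ref{yam}, and let $X$ be an Alexandrov space with curvature $\geq-1$. Suppose that a finite group $G$ acts isometrically on $X$ and $Y$, and that $h:X\to Y$ is an equivariant $(\eps,\ell)$-submetry with $0<\eps\leq\delta^4\ell$. Then there is an equivariant locally trivial fibration $f:X\to Y$ with $|f(x)h(x)|\leq C\eps$ for all $x$. Moreover $f$ is $(1+\kk)$-Lipschitz and $(1+\kk)$-co-Lipschitz.
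\end{thm}

The constants do not depend on $|G|$ or on the diameters. This is what allows us to apply the theorem to finite covers of any degree.

We begin with the lemma that produces local triviality. Product charts are defined in Appendix \ref{app}.

\begin{lem}\label{key}
Let $x_0$ be a point of an Alexandrov space $X$, let $A_1,\dots,A_m$ be compact sets not containing $x_0$, and put $u=(|A_1\,\cdot|,\dots,|A_m\,\cdot|)$. Let $v_j\in\R^k$ and $\mu_j\geq0$ satisfy
\[
\sum\mu_jv_j=0,\qquad\sum\mu_jv_jv_j^{T}=I.
\]
Put $\mu=\sum\mu_j$ and $c_{ij}=\cos|A_i'A_j'|$, where $A_j'\subset\Sigma_{x_0}$ is the set of directions to $A_j$. Assume that
\begin{equation}\label{angle}
c_{ij}<\langle v_i,v_j\rangle+1/\mu\qquad\text{whenever }i\neq j\text{ and }\mu_i\mu_j>0.
\end{equation}
Let $\mathcal P=\operatorname{Hom}(\R^m,\R^k)\times\R^k$ and $T_0z=\sum\mu_jz_jv_j$. Then the projection
\[
\mathcal Z=\{(x,T,c)\in X\times\mathcal P:\ Tu(x)=c\}\longrightarrow\mathcal P
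\]
has a product chart at $(x_0,T_0,T_0u(x_0))$.
\end{lem}

\begin{proof}
The map $T_0$ is onto, and $K=\ker T_0$ contains $\one=(1,\dots,1)$. We first find a positive semidefinite matrix $Q$ such that
\begin{equation}\label{Q}
\im Q=K,\qquad c_{ij}+Q_{ij}<0\quad(i\neq j).
\end{equation}

Suppose that all $\mu_j$ are positive. Choose $\sigma\in(0,1/\mu)$ such that \eqref{angle} holds with $\sigma$ in place of $1/\mu$. Let $D=\operatorname{diag}(\mu_j)$, let $V$ be the matrix with rows $v_j$, and set
\[
Q=D^{-1}-VV^T-\sigma\one\one^T.
\]
The columns of $D^{1/2}V$ are orthonormal. They are orthogonal to $D^{1/2}\one$, whose squared length is $\mu$. Hence $D^{1/2}QD^{1/2}$ is positive semidefinite with image $(\im D^{1/2}V)^\perp$. So $\im Q=\ker V^TD=K$, and \eqref{Q} holds.

In general, let $Q^0$ be this matrix for the indices with $\mu_j>0$, extended by zero. If $\mu_j=0$, the $j$-th coordinate vector $e_j$ lies in $K$. Put
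\[
Q=Q^0+\sum_{\mu_j=0}\Big(\frac2te_j-t\one\Big)\Big(\frac2te_j-t\one\Big)^T.
\]
For small $t>0$ the image is $K$. An entry with $\mu_i\mu_j>0$ changes by at most $mt^2$, and every other off-diagonal entry is at most $-2+mt^2$. So \eqref{Q} holds again.

Give $K$ the inner product for which the gradients $\tau_j\in K$ of the coordinate functions $z_j|_K$ have Gram matrix $Q$. Extend it to an inner product on $W=\R^m\times\mathcal P$, and let $w_0=(u(x_0),T_0,T_0u(x_0))$.

Near $w_0$ the equation $Tz=c$ defines the intersection of $k$ smooth hypersurfaces of $W$. Let $s=(s_1,\dots,s_k)$ be their signed distance functions. Let $\pi$ be affine coordinates on $\mathcal P$ vanishing at $w_0$, and let $\mathcal L$ be the linear span of the components of $s$ and $\pi$. Taking the gradient at $w_0$ is an isomorphism from $\mathcal L$ to $K^\perp\subset W$.

Put $d=\dim K^\perp$. Choose unit vectors $n_0,\dots,n_d\in K^\perp$ with $\langle n_a,n_b\rangle=-1/d$ for $a\neq b$. For small $t>0$ choose $g_j,H_a\in\mathcal L$ such that, at $w_0$,
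\[
\nabla(g_j-z_j)=-\tau_j+tn_0\quad(1\leq j\leq m),\qquad\nabla H_a=n_a\quad(1\leq a\leq d).
\]
On the Alexandrov space $X\times W$ consider the functions $H_a$ and
\[
F_j=|A_j\,\cdot|-z_j+g_j.
\]

These functions are admissible near $(x_0,w_0)$. Indeed, $|A_j\,\cdot|$ is the distance from the product of $A_j$ with a closed ball of $W$. The remaining terms are linear combinations of signed distances from smooth hypersurfaces of $W$. Up to a constant, a signed distance of either sign is locally the distance from the product of a closed ball of $X$ with a compact piece of a parallel hypersurface.

Directions tangent to $X$ are orthogonal to directions tangent to $W$. So the scalar products of Theorem \ref{per} are
\[
\langle F_i,F_j\rangle=c_{ij}+Q_{ij}+t^2,\qquad\langle F_j,H_a\rangle=-t/d,\qquad\langle H_a,H_b\rangle=-1/d
\]
for $i\neq j$ and $a\neq b$. For small $t$ they are all negative. Along the vector $-\one-n_0\in W$, the derivative of $F_j$ is $1-t>0$ and that of $H_a$ is $1/d>0$. By Theorem \ref{per}, the map $(F,H)$ has a product chart at $(x_0,w_0)$.

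The map $(u-z,s,\pi)$ differs from $(F,H)$ by a linear isomorphism of the target, so it also has a product chart. Restrict this chart to the set where $u-z=0$ and $s=0$. Near $(x_0,w_0)$ that set is a copy of $\mathcal Z$, and $\pi$ is the projection to $\mathcal P$.
\end{proof}

We now turn to Theorem \ref{gen}. As in \cite{Fuk,Yam91}, the map will be obtained by comparing distance functions on $X$ with distance functions on $Y$. Fix the scales
\[
\rho=\delta\ell,\qquad r=\delta\rho,\qquad r'=\delta r,
\]
so that $\eps\leq\delta r'$. By Theorem \ref{bgp}, every $y\in Y$ has a $(1+\kk)$-bi-Lipschitz chart $\psi_y:B(y,10\rho)\to\R^k$ with $\psi_y(y)=0$ whose image contains the ball of radius $5\rho$. In particular $Y$ is a topological manifold.

For $a\in Y$ let $\hat a$ be the closure of $h^{-1}(\bar B(a,\eps))$. It is compact, and repeated use of (S2) shows that it is nonempty. By (S1) and (S2),
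\begin{equation}\label{lift}
\big||\hat a\,x|-|a\,h(x)|\big|\leq2\eps\qquad\text{if }|a\,h(x)|\leq5\rho.
\end{equation}

Fix $b_0\in Y$ and write $\psi=\psi_{b_0}$. For a unit vector $w\in\R^k$, we say that $a$ has \emph{type $w$} if $\psi(a)=\rho(w+O(\kk))$. A direction at $x\in X$ has type $w$ if it is the direction of a shortest path to such a set $\hat a$.

\begin{lem}\label{calc}
Let $x\in X$ satisfy $|h(x)b_0|\leq3r$. Let $\xi,\xi'\in\Sigma_x$ have types $w,w'$.
\begin{enumerate}[(a)]
\item $\cos\angle(\xi,\xi')\leq\langle w,w'\rangle+\kk$.
\item There is a map $\zeta_x:\Sigma_x\to\R^k$ such that, for all such $\xi$ and all $\eta\in\Sigma_x$,
\[
\cos\angle(\xi,\eta)=\langle w,\zeta_x(\eta)\rangle+O(\kk).
\]
Moreover $|\zeta_x|\leq1+\kk$ and $\zeta_x(\xi)=w+O(\kk)$.
\item Let $|h(x')b_0|\leq3r$ and $0<|xx'|\leq r$, and let $\eta$ be a direction from $x$ to $x'$. If $a$ has type $w$, then
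\[
|\hat a\,x'|-|\hat a\,x|=-|xx'|\big(\langle w,\zeta_x(\eta)\rangle+O(\kk)\big).
\]
\end{enumerate}
The same statements hold in $Y$, with $h$ the identity and $\hat a$ replaced by $a$. In that case $|\zeta_x(\eta)|=1+O(\kk)$ in (c).
\end{lem}

\begin{proof}
Let $z\in\hat a$ and $z'\in\hat a'$ be the endpoints of the two shortest paths. By \eqref{lift} these paths have length $\rho(1+O(\kk))$. By (S1),
\[
|zz'|\geq|aa'|-3\eps\geq\rho(|w-w'|-\kk).
\]
Since $\rho\leq\delta$, angle comparison gives (a).

By (a), a direction $\xi^-$ of type $-w$ makes an angle at least $\pi-\kk$ with $\xi$. Triangles in $\Sigma_x$ have perimeter at most $2\pi$. Hence
\begin{equation}\label{opp}
\cos\angle(\xi,\eta)+\cos\angle(\xi^-,\eta)=O(\kk)\qquad\text{for all }\eta\in\Sigma_x.
\end{equation}
Choose directions $\xi_l^\pm$ of types $\pm e_l$, and put $\zeta_x(\eta)=(\cos\angle(\xi_l^+,\eta))_{l=1}^k$. Apply \eqref{LS} to the following directions: $\xi$ with weight $1$; for each $l$, the direction $\xi_l^\pm$ whose sign is opposite to that of $\langle w,e_l\rangle$, with weight $|\langle w,e_l\rangle|$; and $\eta$ with weight $t>0$. By (a), the terms not involving $\eta$ add up to at most $\kk$. Using \eqref{opp} we obtain
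\[
0\leq\kk+2t\big(\cos\angle(\xi,\eta)-\langle w,\zeta_x(\eta)\rangle+\kk\big)+t^2.
\]
The choice $t=\sqrt\kk$ gives $\cos\angle(\xi,\eta)\geq\langle w,\zeta_x(\eta)\rangle-\kk$. The reverse inequality follows by applying this to $\xi^-$ and using \eqref{opp}. Taking $w$ parallel to $\zeta_x(\eta)$ gives $|\zeta_x|\leq1+\kk$. Taking $\eta=\xi$ then gives $\zeta_x(\xi)=w+O(\kk)$. This proves (b).

For (c), let $a^+=a$, let $a^-$ have type $-w$, and put
\[
\Delta^\pm=\frac{|\hat a^\pm x'|-|\hat a^\pm x|}{|xx'|}.
\]
Since $|xx'|\leq\delta\rho$, hinge comparison at $x$ and (b) give $\Delta^\pm\leq\mp\langle w,\zeta_x(\eta)\rangle+\kk$. The same two inequalities at $x'$ add up to $\Delta^++\Delta^-\geq-\kk$. Together these prove (c).

The proofs in $Y$ are identical. The last assertion follows from (c) and Theorem \ref{bgp}, applied to the strainer $\psi^{-1}(\pm\rho e_l)$.
\end{proof}

Next we choose the distance functions. Let $\{y_\beta\}$ be a maximal $r$-separated subset of $Y$, and put
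\[
a_{\beta l}^\pm=\psi_{y_\beta}^{-1}(\pm\rho e_l),\qquad\chi_\beta=\max\{0,\,2-|y_\beta\,\cdot|/r\},\qquad\theta_\beta=\chi_\beta\Big(\sum\chi_{\beta'}^2\Big)^{-1/2}.
\]
By volume comparison, at most $C$ of the $\chi_\beta$ are nonzero at any point. To make the construction equivariant we use all translates. For $j=(g,\beta,l)$ with $g\in G$ and $1\leq l\leq k$, set
\[
y_j=gy_\beta,\qquad a_j^\pm=ga_{\beta l}^\pm,\qquad\theta_j(b)=|G|^{-1/2}\theta_\beta(g^{-1}b).
\]
Let $J$ be the set of these indices. Then $\sum_j\theta_j^2=k$, and $b\mapsto(\theta_j(b))$ is $C/r$-Lipschitz as a map into $\ell^2(J)$.

Let $\gamma_{ij}(b)$ be the cosine of the Euclidean comparison angle at $b$ between $a_i^+$ and $a_j^+$. Define finitely supported matrices
\[
\Theta(b)=\operatorname{diag}(\theta_j(b)),\qquad P(b)=\big(\theta_i(b)\theta_j(b)\gamma_{ij}(b)\big),
\]
where an entry of $P$ is zero if $\theta_i\theta_j=0$.

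On $B(b_0,r)$ only the indices in $J_0=\{j:|y_jb_0|\leq3r\}$ contribute. For $j\in J_0$ let $w_j$ be the unit vector in the direction of $\psi(a_j^+)$. Comparing distances in the two charts, we see that $a_j^\pm$ has type $\pm w_j$, and that the $k$ vectors $w_j$ with given $(g,\beta)$ are orthonormal up to $O(\kk)$. Also $\gamma_{ij}=\langle w_i,w_j\rangle+O(\kk)$ on $B(b_0,r)$.

\begin{lem}\label{proj}
The spectrum of $P(b)$ lies within $\kk$ of $\{0,1\}$. The spectral projection $\Pi(b)$ for the part near $1$ has rank $k$ and is locally $C/r$-Lipschitz in the operator norm. For $b\in B(b_0,r)$ there are vectors $v_j(b)=w_j+O(\kk)$, $j\in J_0$, such that the matrix $U(b)$ with rows $\theta_j(b)v_j(b)$ is an isometry from $\R^k$ onto $\im\Pi(b)$.
\end{lem}

\begin{proof}
Let $U_*$ be the matrix with rows $\theta_j(b)w_j$. Since $\sum\theta_j^2=k$, we have
\[
U_*^TU_*=I+O(\kk),\qquad P=U_*U_*^T+O(\kk)
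\]
in the Hilbert--Schmidt norm. This gives the statements on the spectrum and the rank. The functions $\gamma_{ij}$ are $C/\rho$-Lipschitz on $B(b_0,r)$, so $P$ is $C/r$-Lipschitz there. By the spectral gap, so is $\Pi$.

Put $U=\Pi U_*(U_*^T\Pi U_*)^{-1/2}$. This is an isometry onto $\im\Pi$, and $U=U_*+O(\kk)$. We have $U=PUS^{-1}$, where $S=U^TPU=I+O(\kk)$. If $U_i$ denotes the $i$-th row of $U$, the $j$-th row of $PU$ is $\theta_j\sum_i\gamma_{ji}\theta_iU_i$. By the Cauchy--Schwarz inequality,
\[
\sum_i\gamma_{ji}\theta_iU_i=w_j^TU_*^TU+O(\kk)=w_j^T+O(\kk).
\]
Multiplying by $S^{-1}$ gives the vectors $v_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}]
Put
\[
q_j(b)=\tfrac12(|a_j^-b|-|a_j^+b|),\qquad\hat q_j(x)=\tfrac12(|\hat a_j^-x|-|\hat a_j^+x|),
\]
and consider the equation
\begin{equation}\label{eq}
\Pi(b)\Theta(b)\big(\hat q(x)-q(b)\big)=0.
\end{equation}
We will define $f(x)$ as its unique solution $b$ in $B(h(x),r')$.

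Fix $x_0$ and take $b_0=h(x_0)$. For $x\in\bar B(x_0,r')$ and $b\in\bar B(b_0,3r')$ set
\[
M(b)=U(b_0)^T\Pi(b)\Theta(b),\qquad e(x,b)=M(b)\big(\hat q(x)-q(b)\big)\in\R^k.
\]
Since $\Pi(b)=\Pi(b_0)+O(\kk)$, equation \eqref{eq} is equivalent to $e(x,b)=0$.

As a map from $\ell^\infty(J_0)$ to $\R^k$, the matrix $M(b)$ has norm at most $\sqrt k$ and is $C/r$-Lipschitz in $b$. It sends $(\langle w_j,\zeta\rangle)_j$ to $\zeta+O(\kk)|\zeta|$. By \eqref{lift}, the entries of $\hat q(x)-q(b)$ with index in $J_0$ are at most $Cr'=C\delta r$ in absolute value. Therefore Lemma \ref{calc}(c), in $X$ and in $Y$, gives
\begin{align}
e(x',b)-e(x,b)&=|xx'|\big(\zeta_x(\eta)+O(\kk)\big),\label{ex}\\
|e(x,b')-e(x,b)|&=|bb'|\big(1+O(\kk)\big),\label{eb}
\end{align}
where $\eta$ is a direction from $x$ to $x'$.

By \eqref{eb} and invariance of domain, $e(x_0,\cdot)$ is injective and open on $B(b_0,r')$, and its image contains the ball of radius $r'/2$ about $e(x_0,b_0)$. By \eqref{lift} we have $|e(x_0,b_0)|\leq2\sqrt k\,\eps$. So \eqref{eq} has a unique solution $f(x_0)$ in $B(b_0,r')$, and $|f(x_0)b_0|\leq C\eps$. All the data in \eqref{eq} are permuted by $G$, so $f$ is equivariant.

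For $x\in\bar B(x_0,r')$ we have $e(x,f(x))=e(x_0,f(x_0))=0$. Hence \eqref{ex} and \eqref{eb} give
\begin{equation}\label{ratio}
|f(x)f(x_0)|=|xx_0|\big(|\zeta_{x_0}(\eta)|+O(\kk)\big),
\end{equation}
where $\eta$ is a direction from $x_0$ to $x$. In particular $f$ is $(1+\kk)$-Lipschitz. It is proper, because it is close to $h$.

To see that $f$ is co-Lipschitz, let $|b\,f(x_0)|<r'/10$. Let $\kk_0$ be the error in \eqref{ex} plus the error in Lemma \ref{calc}(b), and put $\lambda=1-2\kk_0$. Choose $x$ minimizing $|e(x,b)|+\lambda|xx_0|$ on $\bar B(x_0,r')$. Then
\[
\lambda|xx_0|\leq|e(x_0,b)|\leq(1+\kk)|b\,f(x_0)|,
\]
so $x$ is an interior point. If $e(x,b)\neq0$, move $x$ in a direction of type $-e(x,b)/|e(x,b)|$. By \eqref{ex}, $|e|$ decreases at a rate larger than $\lambda$, which contradicts minimality. So $e(x,b)=0$, and hence $f(x)=b$. This proves the co-Lipschitz estimate locally. It holds globally because $Y$ is a length space.

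It remains to prove local triviality. Let $b_1=f(x_0)$. We apply Lemma \ref{key} to the sets $\hat a_j^\pm$, $j\in J_0$, with vectors $\pm v_j(b_1)$ and weights $\theta_j(b_1)^2/2$. The weighted sum of the vectors is zero by symmetry. The second identity required in Lemma \ref{key} is $U(b_1)^TU(b_1)=I$. The total weight is $k$, so \eqref{angle} follows from Lemma \ref{calc}(a) once $\kk<1/k$.

For $b$ near $b_1$ define $(T(b),c(b))\in\mathcal P$ by
\[
T(b)z=U(b_1)^T\Pi(b)\Theta(b)\Big(\frac{z_j^+-z_j^-}2\Big)_j,\qquad c(b)=T(b)\big(|a_j^\pm b|\big)_{j,\pm}.
\]
This pair depends continuously on $b$. We have $T(b_1)=T_0$, and \eqref{eq} is equivalent to $T(b)u(x)=c(b)$. Near $(x_0,b_1)$ the solution set of \eqref{eq} is the graph of $f$. So near this point the graph, with its projection to $Y$, is the pullback of $\mathcal Z\to\mathcal P$ under $b\mapsto(T(b),c(b))$.

By Lemma \ref{key}, $f$ therefore has a product chart at $x_0$. Since $x_0$ is arbitrary and $f$ is proper, Theorem \ref{sie} shows that $f$ is a locally trivial fibration.
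\end{proof}

\begin{proof}[Proof of Theorem \ref{yam}]
There is a $2\eps$-Gromov--Hausdorff approximation $h:X\to Y$, and it is a $(4\eps,\ell)$-submetry. Theorem \ref{gen} with trivial $G$ gives a locally trivial fibration $f$ which is a $C\eps$-approximation. We check \eqref{als}.

Let $\eta$ be the direction at $p$ of a shortest path to $q$. Write $\zeta_p(\eta)=\sigma w$ with $\sigma\geq0$ and $|w|=1$. If $|pq|\leq r'$, then \eqref{ratio} gives
\[
|f(p)f(q)|=(\sigma+O(\kk))|pq|.
\]
The same formula holds for longer paths. Indeed, $\eps\leq\delta r'$, so the ratio $|f(p)f(q)|/|pq|$ is $1+O(\kk)$ both for the whole path and for its initial segment of length $r'$.

Let $\xi\in\Sigma_p$ have type $w$, and let $\eta'$ be a direction from $p$ to another point of its fiber. The fiber has diameter at most $C\eps$, so \eqref{ratio} gives $|\zeta_p(\eta')|\leq\kk$. By Lemma \ref{calc}(b),
\[
\angle(\xi,\eta')=\pi/2+O(\kk),\qquad\cos\angle(\xi,\eta)=\sigma+O(\kk).
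\]
Thus $|\angle(\eta,\eta')-\pi/2|\leq\angle(\xi,\eta)+\kk$, and so $\sin\alpha(p,q)\geq\sigma-\kk$.

For the reverse inequality we may assume $\sigma+\kk<1$. Let $q_t$ be the point of the path at distance $t$ from $p$. As $f$ is co-Lipschitz, the fiber through $p$ contains a point $x_t$ with $|q_tx_t|\leq(\sigma+\kk)t$. Letting $t\to0$ and passing to the tangent cone at $p$, we obtain $\alpha(p,q)\leq\arcsin(\sigma+\kk)$.
\end{proof}

\section{Proof of Theorem \ref{nil} and Corollary \ref{cor}}\label{sec3}

It suffices to prove Theorem \ref{nil}, together with the inequality $\dim N\leq n$, for groups $\Lambda$ of step at most $n+1$. Indeed, a group of larger step has a torsion-free quotient of step $n+1$, whose Malcev completion has dimension greater than $n$.

Suppose that this statement fails for spaces $X_i$ with $\diam X_i\to0$ and groups $\Lambda_i\subset N_i$, necessarily nontrivial. After rescaling, the lower curvature bounds and the diameters both tend to $0$. Let $\hat X_i$ be the cover of $X_i$ with deck group $\Lambda_i$, and fix $p_i\in\hat X_i$.

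A subsequence of $(\hat X_i,p_i)$ converges to a nonnegatively curved Alexandrov space with transitive isometry group. By the splitting theorem the limit is the product of some $\R^k$, $k\leq n$, with a compact space. We multiply the metrics by factors which tend to $0$ slowly enough. The curvature bounds still tend to $0$, and now
\[
(\hat X_i,p_i)\longrightarrow(\R^k,0).
\]
Fix a nonprincipal ultrafilter. Below, limits and the phrase ``almost all $i$'' refer to it.

We need to compare $\hat X_i$ with $N_i$. Related approximations are obtained in \cite{Zam,Wan} from the structure theory of approximate groups. In our setting a direct argument with convex hulls of logarithms, in the spirit of \cite{BG}, is enough.

\begin{lem}\label{model}
Let $\eps>0$. For almost all $i$ we have $\dim N_i\leq n$, and $N_i$ has a left-invariant metric with the following properties.
\begin{enumerate}[(a)]
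\item Its curvature is at least $-1$, and every point has a $(\dim N_i,\eps)$-strainer whose points lie at distance between $1$ and $2$ from it.
\item There is a $\Lambda_i$-equivariant $(\eps,1)$-submetry $\hat h_i:\hat X_i\to N_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Lambda^b$ be the group of sequences $\gamma=(\gamma_i)$ with $\gamma_i\in\Lambda_i$ and $|p_i\,\gamma_ip_i|$ bounded. It acts isometrically and transitively on $\R^k$.

We claim that it acts by translations. The closure $H$ of its image is a transitive nilpotent Lie group, so its identity component $H_0$ is transitive too. The Zariski closure of $H_0$ in the affine group is connected and nilpotent, so its semisimple elements are central \cite[10.6]{Bor}. The semisimple part of an element of $H_0$ has a nonempty fixed set, which is therefore $H_0$-invariant and equals $\R^k$. Hence $H_0$ is the group of all translations. Since $H$ is nilpotent, the linear part of any element of $H$ is unipotent. Being orthogonal, it is trivial. This proves the claim and gives an epimorphism
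\[
\varphi:\Lambda^b\to\R^k,\qquad|\varphi(\gamma)|=\lim|p_i\,\gamma_ip_i|.
\]

Let $\mathfrak n_i$ be the Lie algebra of $N_i$. Put $B_i=\{\gamma\in\Lambda_i:|p_i\,\gamma p_i|\leq1\}$, and let $C_i$ be the convex hull of $\log B_i$. The group $\Lambda_i$ is generated by elements which move $p_i$ by at most $3\diam X_i$. For large $i$, the set $B_i$ contains these generators and all their iterated commutators. So $C_i$ is the unit ball of a norm $\|\cdot\|_i$ on $\mathfrak n_i$.

If $\varphi(\gamma)=0$, then every fixed power of $\gamma_i$ lies in $B_i$ for almost all $i$. Therefore
\begin{equation}\label{small}
\varphi(\gamma)=0\quad\Longrightarrow\quad\lim\|\log\gamma_i\|_i=0.
\end{equation}

In a nilpotent Lie group of step at most $n+1$, the bracket $[\log a,\log b]$ is a universal rational combination of logarithms of iterated commutators of $a$ and $b$. This follows from the Baker--Campbell--Hausdorff formula by downward induction on the length of brackets. Commutators in $\Lambda^b$ lie in $\ker\varphi$. So \eqref{small} gives $\|[\log a_i,\log b_i]\|_i\to0$ for all choices of $a_i,b_i\in B_i$. By bilinearity,
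\begin{equation}\label{br}
\lim\ \sup_{y,y'\in C_i}\|[y,y']\|_i=0.
\end{equation}

Since $\varphi$ is onto, every $\gamma\in\Lambda^b$ is a finite product of elements on which $|\varphi|<1$. By \eqref{br} and the Baker--Campbell--Hausdorff formula, $\gamma\mapsto(\log\gamma_i)$ is then a homomorphism from $\Lambda^b$ to the ultralimit of the normed spaces $\mathfrak n_i$. By \eqref{small} it has the form $L\circ\varphi$ with $L$ additive. We have $\|Lv\|\leq1$ whenever $|v|<1$, so $L$ is linear and has norm at most $1$. Choose linear maps $L_i:\R^k\to\mathfrak n_i$ with limit $L$. Then
\begin{equation}\label{Li}
\lim\|\log\gamma_i-L_i\varphi(\gamma)\|_i=0\qquad(\gamma\in\Lambda^b).
\end{equation}

Let $D$ be the closed unit ball of $\R^k$. Then $L_i(D)\subset(1+o(1))C_i$. On the other hand, \eqref{Li} gives $\log B_i\subset L_i(D)+\eta_iC_i$ with $\eta_i\to0$. By convexity $C_i\subset L_i(D)+\eta_iC_i$, and hence
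\[
(1-\eta_i)C_i\subset L_i(D).
\]
So $L_i$ is onto and $\dim N_i\leq k\leq n$. The Euclidean norm on $\mathfrak n_i$ with unit ball $L_i(D)$ agrees with $\|\cdot\|_i$ up to a factor $1+o(1)$. Give $N_i$ the corresponding left-invariant metric.

By \eqref{br} the structure constants tend to $0$. So in exponential coordinates these metrics converge smoothly on bounded sets to a Euclidean metric. As $N_i$ is homogeneous, (a) follows.

In each $\Lambda_i$-orbit of $\hat X_i$ choose a point $x^0$ with $|x^0p_i|\leq\diam X_i$, and put $\hat h_i(\gamma x^0)=\gamma$. This map is equivariant, and preimages of bounded sets are bounded. If $x_i\to v\in\R^k$, then \eqref{Li} gives
\[
\hat h_i(x_i)=\exp(L_iv+o(1)).
\]
Each $L_i$ is a linear submetry of Euclidean spaces. Hence, for almost all $i$, conditions (S1) and (S2) hold with $\ell=1$ at all the points $x^0$. By equivariance they hold everywhere.
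\end{proof}

\begin{proof}[Proof of Theorem \ref{nil}]
Let $\delta=\min\{\delta(1),\dots,\delta(n)\}$, decreased so that the bound $C\delta^4$ from Theorem \ref{gen} is less than $1/10$ in all these dimensions. Apply Lemma \ref{model} with $\eps=\delta^4$. Fix an index $i$ for which its conclusions hold and $X_i$ has curvature $\geq-1$, and drop it from the notation.

The action of $\Lambda$ on $N$ is proper and cocompact. So the nontrivial elements which move some point by at most $10$ fall into finitely many conjugacy classes. Finitely generated nilpotent groups are residually finite. Hence some normal subgroup $\Lambda'$ of finite index contains none of these elements. Put
\[
X'=\Lambda'\backslash\hat X,\qquad Y=\Lambda'\backslash N,\qquad G=\Lambda/\Lambda'.
\]
Balls of radius $2$ in $N$ embed isometrically into $Y$, so every point of $Y$ has a $(\dim Y,\delta)$-strainer of length $1$. The map $\hat h$ descends to an equivariant $(\delta^4,1)$-submetry $h:X'\to Y$, however large $G$ may be. Theorem \ref{gen} gives an equivariant locally trivial fibration $f':X'\to Y$ within $1/10$ of $h$.

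The group $G$ acts freely on $Y$. So $f'$ descends to a map $f:X\to\Lambda\backslash N$, which agrees with a restriction of $f'$ over each evenly covered open set. Thus $f$ is locally trivial.

Finally, $f'$ has a unique lift $\hat X\to N$ within $1/10$ of $\hat h$. This lift is continuous by (S1), and it is $\Lambda$-equivariant by uniqueness. So $f$ induces the given epimorphism. This contradicts the choice of the sequence $X_i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (i), take $\Lambda=H_1(X;\Z)/\text{torsion}$.

For (ii), Theorem \ref{xy} gives a nilpotent subgroup $\Gamma\subset\pi_1(X)$ of index at most $C(n)$. The corresponding cover has diameter at most $2C(n)\diam X$. After decreasing $\eps(n)$, Theorem \ref{nil} applies to this cover, with $\Lambda$ the quotient of $\Gamma$ by its finite torsion subgroup. The base is aspherical. So the homotopy sequence shows that the fiber $F$ is connected and that $\pi_1(F)$ is this torsion subgroup.

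For (iii), use residual finiteness to choose a torsion-free subgroup $\Gamma_0\subset\Gamma$ of finite index. It embeds into $\Lambda$ as a lattice of $N$. The fibration in (ii) lifts to a fibration of the corresponding cover over $\Gamma_0\backslash N$, and its fiber is the universal cover of $F$.
\end{proof}

\appendix
\section{Some basic facts on Alexandrov spaces}\label{app}

We collect the definitions and results quoted above. A general reference is \cite{BGP}. Covering spaces of an Alexandrov space with curvature $\geq-1$, and its products with Euclidean spaces, again have curvature $\geq-1$. For directions $\eta_1,\dots,\eta_m$ at a point and numbers $\lambda_i\geq0$, the inequality of Lang and Schroeder \cite{LS} states that
\begin{equation}\label{LS}
\sum_{i,j}\lambda_i\lambda_j\cos\angle(\eta_i,\eta_j)\geq0.
\end{equation}

A \emph{$(k,\delta)$-strainer of length $\ell$} at $y$ consists of points $a_1^\pm,\dots,a_k^\pm$ at distance at least $\ell$ from $y$ whose comparison angles satisfy
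\[
\tilde\angle a_l^+ya_l^->\pi-\delta,\qquad\tilde\angle a_l^sya_m^t>\pi/2-\delta\quad(l\neq m,\ s,t\in\{+,-\}).
\]

\begin{thm}[{\cite[Theorem 9.4]{BGP}}]\label{bgp}
Let $Y$ be a $k$-dimensional Alexandrov space with curvature $\geq-1$. Let $a_l^\pm$ be a $(k,\delta)$-strainer of length $\ell\leq1$ at $y$, with $\delta$ small. Then $(|a_1^+\,\cdot|,\dots,|a_k^+\,\cdot|)$ maps $B(y,10\delta\ell)$ onto an open subset of $\R^k$ with bi-Lipschitz constant $1+\kk(k,\delta)$.
\end{thm}

A map $f:X\to Y$ is \emph{$L$-co-Lipschitz} if $f(B(x,t))\supset B(f(x),t/L)$ for all $x$ and $t$. Following \cite{Yam96}, a Gromov--Hausdorff approximation $f$ is a \emph{$\kk$-almost Lipschitz submersion} if, for all $p\neq q$,
\begin{equation}\label{als}
\Big|\frac{|f(p)f(q)|}{|pq|}-\sin\alpha(p,q)\Big|\leq\kk.
\end{equation}
Here $\alpha(p,q)$ is the infimum of the angles $\angle qpx$ over the points $x\neq p$ of the fiber through $p$. It is taken to be $\pi/2$ if there are no such points.

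MCS spaces are defined by induction, starting from the empty set in dimension $-1$. A metrizable space is an $m$-dimensional MCS space if each point is the vertex of a neighborhood homeomorphic to the open cone over a compact $(m-1)$-dimensional MCS space.

We say that a continuous map $E\to B$ has a \emph{product chart} at $e$ if an open neighborhood of $e$ is homeomorphic to $S\times O$, where $S$ is an MCS space and $O\subset B$ is open, in such a way that the map becomes the projection to $O$. Product charts can be shrunk, and they pull back under continuous maps to $B$.

Let $z$ be a point of an Alexandrov space. We call a function \emph{admissible} at $z$ if near $z$ it is a constant plus a finite sum $\sum a_\alpha|A_\alpha\,\cdot|$, where $a_\alpha>0$ and the $A_\alpha$ are compact sets not containing $z$. This is a special case of Perelman's notion. For two functions represented in this way, by $(a_\alpha,A_\alpha)$ and $(b_\beta,B_\beta)$, put
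\[
\langle F,H\rangle=\sum_{\alpha,\beta}a_\alpha b_\beta\cos|A_\alpha'B_\beta'|,
\]
where $|A'B'|$ is the least angle between a direction from $z$ to $A$ and a direction from $z$ to $B$.

\begin{thm}[Perelman \cite{Per}; see also {\cite[Section 6]{Kap}}]\label{per}
Let $F_1,\dots,F_m$ be admissible at $z$. Suppose that $\langle F_i,F_j\rangle<0$ for $i\neq j$, and that all $F_i$ have positive derivative in some common direction at $z$. Then $(F_1,\dots,F_m)$ has a product chart at $z$.
\end{thm}

\begin{thm}[Siebenmann {\cite[Corollary 6.14]{Sie}}; see also {\cite[Section 5]{Kap}}]\label{sie}
A proper map from a metrizable space to a topological manifold which has a product chart at every point is a locally trivial fibration.
\end{thm}

\begin{thm}[Xu and Yao {\cite[Theorem 1.1]{XY}}]\label{xy}
If an $n$-dimensional Alexandrov space has curvature $\geq-1$ and diameter less than a positive constant depending only on $n$, then its fundamental group has a nilpotent subgroup of index at most $C(n)$.
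\end{thm}

\end{document}
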